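\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\A{{\cal A}}
\def\E{{\cal E}}
\def\HH{{\cal H}}
\def\Sc{{\cal S}}
\def\W{{\cal W}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb H}}
\def\K{{\sf K}}
\def\G{{\sf G}}
\def\uu{{\sf u}}
\def\ba{{\bf a}}
\def\db{\bar{\partial}}
\def\dk{\frac{dk}{2\pi i}}
\def\re{\mathop{\rm Re}}

\begin{document}

\title{Global solutions of the periodic modified Novikov--Veselov equation and deformations of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this article we solve, for all times, the Cauchy problem for the modified Novikov--Veselov (mNV) equation on an arbitrary torus $T=\C/\Lambda$ with arbitrary smooth real initial data $U_0$ (Theorem 1). The classical solution may blow up. We continue it through all its singularities. The continuation satisfies
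$$
U^2=\partial\db\log\tau,\qquad \tau(z,t)=\det\big(I+\K\,{\sf R}(z,t)\big)\geq 0,
$$
where the integral operator $\K$ is constructed from $U_0$, the kernel of ${\sf R}$ is elementary, and $\tau$ is smooth on the whole space-time. It has the following properties:

\begin{itemize}
\item
{\sl at every moment $t$ there are only finitely many singular points $p\in T$, and there are positive integers $n_p$ such that
$$
\int_T U^2(\cdot,t)\,dx\,dy+\pi\sum_p n_p=\int_T U_0^2\,dx\,dy;
$$}

\item
{\sl every singularity is produced from a solution which is smooth at that point by at most $n_p$ M\"obius inversions of moving surfaces;}

\item
{\sl the solution depends continuously on $U_0$, also after the blow-up, and for a dense set of data it is the analytic continuation of the classical solution.}
\end{itemize}

The mNV equation induces deformations of surfaces in $\R^3$ \cite{K}. Taimanov proved that they take tori to tori and preserve the conformal class and the Willmore functional $\W$, as long as the solution stays smooth \cite{T97,T06}. We show that the deformation of every torus can be continued for all times (Theorem 2). Moreover,

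\begin{itemize}
\item
{\sl if $\W<8\pi$, then the deformation is a smooth isotopy of embedded tori in $S^3=\R^3\cup\{\infty\}$, defined for all $t\in\R$, and $U$ is singular exactly where the torus passes through $\infty$. This does happen for some tori with $\W$ arbitrarily close to $2\pi^2$.}
\end{itemize}

The construction also gives global solutions of the periodic focusing Davey--Stewartson II equation (Theorem 3).

Our starting point is the explicit solution on the plane found in \cite{T15}. There a moving Enneper surface meets the centre of an inversion, and $\int U^2$ drops by $\pi$ for one instant. Theorem 1 shows that in the periodic problem all singularities arise from inversions.

On the plane, global well-posedness for large data is known for the defocusing mNV equation \cite{NPT}, whose nonlinearity has the sign opposite to the geometric one. Global solutions with singularities of the focusing Davey--Stewartson II equation on the plane were constructed for a dense set of data in \cite{LV}. Its periodic problem was solved to leading order, for small perturbations of a constant, in \cite{GS}. The periodic problem for KP-II goes back to Krichever \cite{Kr}. Schmidt \cite{S} found that $\int U^2$ drops by multiples of $\pi$ at the boundary of isospectral sets of finite genus. We know of no earlier global existence theorem for the geometric mNV equation with general periodic data.

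We make no assumption on the spectral curve. It may have infinite genus and arbitrary singularities, which matters because spectral curves of tori are always singular \cite{S}. We use only a neighbourhood of infinity, with all handles cut off along very small circles. The rest of the curve is encoded by a Cauchy kernel of the kind introduced by Grinevich and Orlov \cite{GO}. To it we apply the dressing method \cite{ZM} and the determinant construction of Segal and Wilson \cite{SW}. The two main points are that the regular part of this kernel is bounded (Lemma \ref{lkernel}) and that $\tau$ never vanishes on a whole time slice (Proposition \ref{pzeros}).

\section{Preliminary facts}

\subsection{The periodic problem for the mNV equation}

The mNV equation \cite{B} for a real function $U$ of $z=x+iy$ and $t$ is
\begin{equation}
\label{mnv}
U_t=2\re\Big(U_{zzz}+3U_zV+\frac32UV_z\Big),\qquad V_{\bar z}=(U^2)_z .
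\end{equation}
We write $[f]$ for the mean of $f$ over $T$. A {\it classical solution} is a smooth solution on $T\times I$, with $I$ an interval, such that $[V]=0$. Other values of $[V]$ correspond to moving frames.

A classical solution is determined by its initial data. Indeed, let $w$ be the difference of two solutions, let $U,V$ be their half-sums, and put $\Sigma=\partial\db^{-1}$. Then
$$
w_t=2\re\Big(w_{zzz}+3w_zV+\frac32wV_z+6U_z\Sigma(Uw)+3U\partial\Sigma(Uw)\Big).
$$
Multiply by $w$ and integrate. Only the term with $U_z$ survives, because $\partial\Sigma$ has an odd symbol. Since $\Sigma$ is bounded in $L^2$, Gronwall's inequality applies.

\subsection{The Weierstrass representation}

We write quaternions as $f=f_\C+jf_j$ with $f_\C,f_j\in\C$. A quaternionic function is called {\it holomorphic} if both components are holomorphic. Let $\dagger$ be the anti-automorphism of $\Q$ which fixes $1,i,j$, so that $f^\dagger=f_\C+j\bar f_j$. We identify its fixed space with $\R^3$. In $\partial=\frac12(\partial_x-i\partial_y)$ and $\db=\frac12(\partial_x+i\partial_y)$ the unit $i$ multiplies from the left, and $d$ is the differential in $x,y$. For $\psi=\psi_1+j\psi_2$ the linear system associated with (\ref{mnv}), see \cite{T15}, reads
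\begin{equation}
\label{lin}
\db\psi+jU\psi=0,\qquad \psi_t=\A\psi,\qquad
\A=\partial^3+\db^3+3(V+jU_z)\partial+\frac32V_z-3jUV .
\end{equation}

If $\varphi$ and $\psi$ solve the first (Dirac) equation, then the form $\varphi^\dagger dz\,\psi$ is closed. The Weierstrass formula
\begin{equation}
\label{weier}
dF=\psi^\dagger dz\,\psi
\end{equation}
defines a conformal map $F$ into $\R^3$ with {\it potential} $U=\frac12|\psi|^2H$, where $H$ is the mean curvature. Every conformal immersion of $T$ has this form, with $\psi(z+\lambda)=\pm\psi(z)$ for $\lambda\in\Lambda$, and its Willmore functional is $\W=\int H^2dA=4\int_TU^2dx\,dy$ \cite{T97,T06}. An {\it mNV deformation} is a smooth family $F(\cdot,t)$ given by (\ref{weier}), where $U,V$ solve (\ref{mnv}) and $\psi$ solves (\ref{lin}).

If a surface $S$ is defined by $\psi$, then the inverted surface $-S^{-1}$ is defined by $\psi S^{-1}$ and has the potential
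\begin{equation}
\label{inv}
\widetilde U=U+(\psi S^{-1}\psi^\dagger)_j .
\end{equation}
This is the Moutard transformation of \cite{YLW} in the geometric form of \cite{T1}. We say that $\widetilde U$ is {\it obtained from $U$ by an inversion} if both $S$ and $-S^{-1}$ are mNV deformations.

\subsection{Zeros of logarithmically subharmonic functions}

\begin{lemma}
\label{lsub}
Let $\tau\geq0$ be smooth on $\C$, $\tau\not\equiv0$, and let $\varrho=\partial\db\log\tau\geq0$ wherever $\tau>0$. Then the zeros $p$ of $\tau$ are isolated and have finite even orders $2n_p$, and
$$
\partial\db\log\tau=\varrho+\pi\sum n_p\delta_p
$$
as distributions. In a smooth family of such functions this measure varies weakly continuously. If
\begin{equation}
\label{quasi}
\tau(z+\lambda)=\tau(z)\exp\big(2c\re(\bar\lambda z)+c_\lambda\big),\qquad\lambda\in\Lambda,
\end{equation}
then its total mass on $T$ is $c\,{\rm Area}(T)$.
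\end{lemma}

\begin{proof}
The function $\log\tau$ is subharmonic on $\C$. The mass of $\frac1{2\pi}\Delta\log\tau$ at $p$ is the limit of $\max_{|z-p|=r}\log\tau/\log r$ as $r\to0$, that is, the order of vanishing of $\tau$. This order is therefore finite, and it is even because $\tau\geq0$. A locally finite measure has locally finitely many atoms of mass at least $\pi$, so the zeros are isolated.

In a family, the densities converge away from the zeros. The mass of a small disc around a zero converges too, since it is given by a boundary integral. This proves weak continuity. Finally, (\ref{quasi}) makes $\partial\log\tau-c\bar z$ a periodic distribution, whose $\db$-derivative has zero mean.
\end{proof}

\section{Bloch functions and the Cauchy kernel}
\label{sbloch}

\subsection{Bloch functions near infinity}

The asymptotic shape of the spectral curve is known \cite{S,BPP}, but we need it in a quantitative form. Let $\Lambda^*$ be the lattice of those $\nu\in\C$ for which $e_\nu=e^{\nu z-\bar\nu\bar z}$ is $\Lambda$-periodic. Let $10\delta$ be the length of its shortest nonzero vector, and let $B_r$ be the $r$-neighbourhood of its Voronoi cell centred at $0$. Put $\langle\nu\rangle=1+|\nu|$ and, for $f=\sum\hat f(\nu)e_\nu$,
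$$
\|f\|=\sum|\hat f(\nu)|,\qquad \|f\|_1=\sum\langle\nu\rangle|\hat f(\nu)|,\qquad |f|_s=\sup\,\langle\nu\rangle^s|\hat f(\nu)| .
$$

We look for solutions $(\mu_1+j\mu_2)e^{kz+q\bar z}$, with periodic $\mu_1,\mu_2$, of the Dirac equation with potential $U_0$. For $k=\kappa+p$, $\kappa\in\Lambda^*$, the equation becomes $L_\kappa(p,q){\bf v}=0$, where ${\bf v}=(\mu_1,e_\kappa\mu_2)^\top$ and
$$
L_\kappa(p,q)=\begin{pmatrix}\db+q&0\\0&\partial+p\end{pmatrix}-\uu,\qquad
\uu=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad u=U_0e_{-\kappa}.
$$
With $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ we have
\begin{equation}
\label{sym}
J\,\overline{L_\kappa(p,q)}\,J^{-1}=L_\kappa(\bar q,\bar p),\qquad L_\kappa(p,q)^\top=-L_{-\kappa}(-p,-q).
\end{equation}

Assume that $p,\bar q\in B_{2\delta}$ and that $\varepsilon=(\|U_0\|_1+\|U_0\|_1^2)/\langle\kappa\rangle$ is less than a small constant depending only on $\Lambda$. Let $\G$ invert the diagonal part of $L_\kappa$ on nonconstant harmonics and annihilate constants. Its symbol at the frequency $\sigma$ is $O(1/\langle\sigma\rangle)$. The term of $\uu$ containing $\hat U_0(\nu)$ changes $\sigma$ to $\sigma'=\sigma+\nu\mp\kappa$, and
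\begin{equation}
\label{tri}
\langle\kappa\rangle\leq\langle\sigma\rangle\langle\sigma'\rangle\langle\nu\rangle .
\end{equation}
Hence $\G\uu\G=O(\|U_0\|_1/\langle\kappa\rangle)$ with respect to $\|\cdot\|$. The same holds if one or both factors $\G$ are replaced by taking the mean. Therefore $L_\kappa{\bf v}=0$ if and only if
$$
{\bf v}=\sum_{n\geq0}(\G\uu)^n{\bf x}={\bf x}+O(\varepsilon|{\bf x}|),\qquad {\bf x}\in\C^2,\qquad M{\bf x}=0,
$$
where
$$
M=M_\kappa(p,q)={\rm diag}(q,p)-\sum_{n\geq0}[\uu(\G\uu)^n]={\rm diag}(q,p)+O(\varepsilon).
$$
The matrix $M$ is holomorphic in $p,q$ and inherits the symmetries (\ref{sym}).

\begin{lemma}
\label{lgap}
For all $s\geq0$ we have $|M_{12}+\hat U_0(\kappa)|\leq C_s\,\varepsilon\,\langle\kappa\rangle^{-s}|U_0|_s$.
\end{lemma}

\begin{proof}
The term of degree $2n+1$ in $M_{12}$ is bounded by
$$
C^n\sum_{\nu_0+\dots+\nu_{2n}=\kappa}\ \prod_{i=0}^{2n}\frac{|\hat U_0(\nu_i)|}{\langle\sigma_i\rangle},\qquad
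\sigma_i=\sigma_{i-1}+\nu_i-(-1)^i\kappa,\quad\sigma_{-1}=\sigma_{2n}=0.
$$
Some index $i_*$ has $\langle\nu_{i_*}\rangle\geq\langle\kappa\rangle/(2n+1)$. Apply (\ref{tri}) to $\sigma_{i-1},\sigma_i$ for all $i$ of the parity opposite to that of $i_*$. This gives $\prod\langle\sigma_i\rangle^{-1}\leq\langle\kappa\rangle^{-n}\prod_{i\neq i_*}\langle\nu_i\rangle$. So the term is at most $(2n+1)^{s+1}(C\varepsilon)^n\langle\kappa\rangle^{-s}|U_0|_s$, and we sum over $n\geq1$.
\end{proof}

By the contraction principle, the equation $M_{11}(p,\bar p)=0$ has a unique small root $p_\kappa=O(\varepsilon)$. Put
$$
k_\kappa=\kappa+p_\kappa,\qquad a_\kappa=-M_{12}(p_\kappa,\bar p_\kappa),\qquad X=k-k_\kappa,\qquad Y=q-\bar p_\kappa .
$$
By (\ref{sym}), $k_{-\kappa}=-k_\kappa$ and $a_{-\kappa}=\bar a_\kappa$. For $p,\bar q\in B_\delta$, (\ref{sym}) and Cauchy's estimates give
$$
M=\begin{pmatrix}Y&-a_\kappa\\ \bar a_\kappa&X\end{pmatrix}+O\big(\varepsilon(|X|+|Y|)\big).
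$$
Fix $0<c_0\leq1/2$ with $c_0\,{\rm diam}\,B_\delta\leq\delta/2$, and let $|X|>2|a_\kappa|/c_0$. By Rouch\'e's theorem, $\det M$ has exactly one root $q=q(k)$ with $|Y|<c_0|X|$. At this root $\ker M$ is spanned by $(1,x_2)^\top$ with $x_2=O(\varepsilon+|a_\kappa/X|)$, and the first row of $M$ gives $q(k)=O(\varepsilon)$. For $|p|\geq\delta/2$ this is the only root with $|q|\leq\delta$, since $\det M=pq+O(\varepsilon)$. Hence the solutions with $[\mu_1]=1$ obtained in neighbouring cells agree, and $q(-k)=-q(k)$ by (\ref{sym}).

By Lemma \ref{lgap} we can choose radii $r_\kappa=r_{-\kappa}>0$ which decay faster than any power of $|\kappa|$ and satisfy $r_\kappa^2\geq2|a_\kappa|/c_0$. For large $R$ we obtain a Bloch function
$$
\Psi_0(z,k)=\mu(z,k)e^{kz+q(k)\bar z},\qquad\mu=\mu_1+j\mu_2,
$$
which is holomorphic in $k$ on
$$
\Omega'=\{|k|>R\}\setminus\bigcup\{|k-k_\kappa|\leq r_\kappa^2\}.
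$$
There $\|\mu\|$ is bounded, $\|\mu_1-1\|=O(1/k)$ and $|q|\leq\delta/4$. Multiplying $\mu$ by an even function $1+O(1/k)$, we arrange that
\begin{equation}
\label{norm}
[\mu_1(\cdot,k)\mu_1(\cdot,-k)]=1 .
\end{equation}

Let $\gamma_0=-\gamma_0$ be a smooth Jordan curve which surrounds the disc $|k|\leq R+10\delta$ and stays at distance at least $3\delta$ from $\Lambda^*$. For $\kappa$ outside $\gamma_0$ let $\gamma_\kappa$ be the circle $|k-k_\kappa|=r_\kappa$. All these contours are oriented counterclockwise. We denote any one of them by $\gamma$, their union by $\Gamma$, and their common exterior by $\Omega$. As $k\to\infty$ in $\overline\Omega$,
\begin{equation}
\label{asym}
\|\mu-1\|=O(1/k),\qquad kq(k)\to-[U_0^2].
\end{equation}
The second relation follows from $kq[\mu_1]=k[U_0\mu_2]=-[U_0^2\mu_1]+[\mu_2\,\partial U_0]$.

\subsection{The bilinear identity}

Put $\Phi_0(w,k)=\Psi_0(w,-k)^\dagger$.

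\begin{lemma}
\label{lbil}
For every contour $\gamma$ and all $z,w\in\C$ we have $\oint_\gamma\Psi_0(z,k)\,\dk\,\Phi_0(w,k)=0$.
\end{lemma}

\begin{proof}
Write $\Psi_0=\psi_1+j\psi_2$ and $N_{ab}=\oint_\gamma\psi_a(z,k)\psi_b(w,-k)\dk$. The integral in question equals $N_{11}-\bar N_{22}+j(N_{21}+\bar N_{12})$. So we have to prove that $J\bar NJ^{-1}=N$.

Let $\gamma=\gamma_\kappa$. We may replace it by the circle $|p|=\delta$. Consider
$$
N'=\oint_{|p|=\delta}\oint_{|q|=\delta}e^{p(z-w)+q(\bar z-\bar w)}L_\kappa(p,q)^{-1}(z,w)\,\frac{dq}{2\pi i}\,\frac{dp}{2\pi i},
$$
where $L_\kappa^{-1}(z,w)$ is the distribution kernel with respect to the normalized measure on $T$. The first symmetry (\ref{sym}) gives $J\bar N'J^{-1}=N'$. Now integrate in $q$. The only pole is $q(k)$. By the second symmetry, the kernel of $L_\kappa^\top$ at this pole is spanned by the vector ${\bf v}(\cdot,-k)$ belonging to $-\kappa$. By (\ref{norm}), $[{\bf v}(\cdot,-k)^\top(\partial_qL_\kappa){\bf v}(\cdot,k)]=1$. Hence the pole is simple, with residue ${\bf v}(z,k){\bf v}(w,-k)^\top$. It follows that $N=D(z)N'D(w)^{-1}$ with $D(z)={\rm diag}(e^{\kappa z},e^{\bar\kappa\bar z})$. Since $J\bar DJ^{-1}=D$, the claim follows.

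For $\gamma=\gamma_0$ replace $U_0$ by $sU_0$, $0\leq s\leq1$. The Bloch function on $\gamma_0$ is defined for all these $s$ and is real-analytic in $s$. For small $s$ the construction applies to every $\kappa\in\Lambda^*$. Then the integral is a finite sum of integrals over circles $|k-\kappa|=\delta$, and these vanish as above. By analyticity it vanishes for $s=1$.
\end{proof}

\subsection{The Cauchy kernel}

For $k,l\in\Omega'$ the form $\Phi_0(w,k)\,dw\,\Psi_0(w,l)$ is closed. Each of its two complex components has the shape $e^{\sigma w+\sigma'\bar w}(f\,dw+f'd\bar w)$ with $\|f\|,\|f'\|\leq C$, where
$$
(\sigma,\sigma')=\big(l-k,\ q(l)-q(k)\big)\qquad\mbox{and}\qquad(\sigma,\sigma')=\big(l-\overline{q(k)},\ q(l)-\bar k\big),
$$
respectively. Such a form has the primitive
\begin{equation}
\label{prim}
e^{\sigma w+\sigma'\bar w}\sum c_\nu e_\nu(w),\qquad c_\nu=\frac{\hat f(\nu)}{\sigma+\nu}=\frac{\hat f'(\nu)}{\sigma'-\bar\nu},
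\end{equation}
provided $D_\nu=|\sigma+\nu|+|\sigma'-\bar\nu|\neq0$ for all $\nu$. Let $\chi(k,l)$ be the value of the resulting quaternionic primitive at $w=0$. Thus
\begin{equation}
\label{ray}
\chi(k,l)=\int_\infty^0\Phi_0(w,k)\,dw\,\Psi_0(w,l)
\end{equation}
along any ray on which $\re\big((l+\overline{q(l)}-k-\overline{q(k)})w\big)\to-\infty$.

\begin{lemma}
\label{lkernel}
The function $h(k,l)=\chi(k,l)-\frac1{l-k}$ has the following properties:

{\rm (A1)} it is smooth on $\overline\Omega\times\overline\Omega$, holomorphic in $l$, and $|h(k,l)|\leq C/\langle k-l\rangle$;

{\rm (A2)} $h(k,l)^\dagger=h(-l,-k)$.
\end{lemma}

\begin{proof}
Property (A2) follows from the definition. For (A1) we first show that $D_\nu\geq|k-l|/2$ on $\Omega'\times\Omega'$. If $|k-l|\geq\delta$, this follows from $D_\nu\geq|\sigma+\bar\sigma'|\geq|k-l|-\delta/2$.

Let $|k-l|<\delta$. In the first component, $D_0\geq|k-l|$ and $D_\nu\geq\delta$ for $\nu\neq0$. By (\ref{norm}), $c_0-1/(l-k)$ is holomorphic across $k=l$. In the second component, $D_\nu\geq\delta$ unless $\nu=-\kappa$ with $|l-\kappa|<2\delta$. In that case, since $|Y|\leq|X|/2$,
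$$
D_\nu=|X(l)-\overline{Y(k)}|+|Y(l)-\overline{X(k)}|\geq\frac12\big(|X(k)|+|X(l)|\big).
$$
This is positive and at least $|k-l|/2$. So on $\Omega'\times\Omega'$ the component $h_\C$ is holomorphic in $(k,l)$, the component $h_j$ is holomorphic in $(\bar k,l)$, and $|h|\leq C/|k-l|$.

It remains to bound $h$ for $|k-l|<\delta$. If $k$ is at distance more than $2\delta$ from all $k_\kappa$, we apply the maximum principle in $l$. Near $k_\kappa$ the same principle, on the disc $|l-k|\leq|X(k)|/4$, gives
$$
|h|\leq\frac{C}{|X(k)|+|X(l)|}\qquad\mbox{for}\quad 2r_\kappa^2\leq|X(k)|,|X(l)|\leq4\delta .
$$
Expand each component in a double Laurent series. Estimate the coefficients on the inner circle for negative exponents and on the outer circle for the others. For $r_\kappa\leq|X(k)|,|X(l)|\leq3\delta$, the terms with two negative exponents sum to $O(r_\kappa^{-2}\cdot r_\kappa\cdot r_\kappa)=O(1)$. For the other terms one variable lies on the outer circle, where $|h|\leq C$, so they also sum to $O(1)$.
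\end{proof}

\section{The tau function}
\label{stau}

\subsection{Admissible kernels}

Let $L^2(\Gamma)$ be the space of $\Q$-valued functions, square integrable with respect to arc length. All operators below commute with left multiplication by $\Q$. Traces and determinants \cite{Si} are taken over $\C$, acting from the left. By the operator with kernel $h$ we mean
$$
(\K f)(l)=\oint_\Gamma f(k)\,\dk\,h(k,l).
$$
Since the radii decay rapidly, {\sl every polynomially bounded kernel is Hilbert--Schmidt.}

Let $\Pi$ be the operator with kernel $1/(l-k)$, where $l$ tends to $\Gamma$ from $\Omega$. Its diagonal blocks are Cauchy projections and the remainder is Hilbert--Schmidt. So $\Pi$ is a bounded projection. Its kernel $\HH_+$ consists of the functions which extend inside each contour as functions of the Hardy class. The elements of its range $\HH_-$ extend holomorphically to $\Omega$. By Cauchy's formula, $\HH_-$ contains every function which is holomorphic in $\Omega$, continuous in $\overline\Omega$, and $O(1/k)$.

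Introduce the form
$$
\{f,f'\}=\oint_\Gamma f(k)\,\dk\,f'(-k)^\dagger=-\{f',f\}^\dagger .
$$
Both $\HH_\pm$ are isotropic by Cauchy's theorem. For $\HH_-$ it suffices to check this on the dense set of functions $\Pi\rho$ with $\rho$ smooth and supported on finitely many contours.

Let $h$ be any kernel satisfying (A1) and (A2). Then $h(k,\cdot)\in\HH_-$ and $(\K f)(l)=\{f,h(-l,\cdot)\}$. Hence $\Pi\K=\K$ and $\K\Pi=0$, so
$$
P=\Pi+\K
$$
is a projection onto $\HH_-$. By (A2), $\{\K f,f'\}=-\{f,\K f'\}$, and therefore
\begin{equation}
\label{adj}
\{Pf,f'\}+\{f,Pf'\}=\{f,f'\}.
\end{equation}
In particular $W=\ker P$ is isotropic. We call $h$ {\it admissible} if, in addition,

(A3) $W$ is invariant under multiplication by the indicator $1_\gamma$ of each contour.

\begin{proposition}
\label{padm}
The kernel of Lemma \ref{lkernel} is admissible. Its space $W$ contains all functions $\Psi_0(z,\cdot)1_\gamma$, and
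\begin{equation}
\label{W}
W=\Big\{f:\ \oint_\gamma f(k)\,\dk\,\Phi_0(w,k)=0\ \mbox{ for all $\gamma$ and $w$}\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $W_0$ be the span of the functions $\Psi_0(z,\cdot)1_\gamma$. The right-hand side of (\ref{W}) is its annihilator $W_0^\perp$, and $W_0\subset W_0^\perp$ by Lemma \ref{lbil}. If $l$ is far from $\gamma$, then one ray in (\ref{ray}) serves for all $k\in\gamma$. So for $f\in W_0^\perp$ we have $\oint_\gamma f\dk\chi(k,l)=0$, first for such $l$ and then, by analyticity, for all $l\in\Omega$. Thus $W_0\subset W_0^\perp\subset W\subset W^\perp\subset W_0^\perp$.
\end{proof}

\subsection{Solutions of the mNV equation}

Until the end of Section \ref{smoutard}, $h$ is an arbitrary admissible kernel. Put
$$
\theta(k)=kz+k^3t,\qquad g=e^{\theta}\ \mbox{ on }\gamma_0,\qquad g=e^{\theta-\re\theta(k_\kappa)}\ \mbox{ on }\gamma_\kappa .
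$$
Locally uniformly in $(z,t)$, the functions $g^{\pm1}$ are bounded on $\Gamma$ and all their derivatives are polynomially bounded. Let $G$ be right multiplication by $g$. It preserves $\HH_+$. It also preserves the form, since $g(k)g(-k)=1$. Put $\K_g=G^{-1}\K G$ and $W_{z,t}=G^{-1}W$. This space is isotropic, and
\begin{equation}
\label{Wzt}
W_{z,t}=\{f:\ f+\K_gf\in\HH_+\}=\{f:\ fe^\theta1_\gamma\in W\mbox{ for all }\gamma\}.
\end{equation}

The operator ${\sf R}=G\Pi G^{-1}-\Pi$ has the kernel $(g(l)/g(k)-1)/(l-k)$. So ${\sf R}$ and $\K_g$ depend smoothly on $(z,t)$ in the Hilbert--Schmidt norm. We define the smooth function
\begin{equation}
\label{tau}
\tau(z,t)=\det(I+\K{\sf R})=\det(I+\K_g\Pi).
\end{equation}
It is nonnegative, because the operator is $\Q$-linear. Let $Z$ be its zero set. By (\ref{Wzt}), $\Pi$ maps $\ker(I+\K_g\Pi)$ isomorphically onto
$$
N_{z,t}=W_{z,t}\cap\HH_-,
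$$
with inverse $-\K_g$. Outside $Z$, therefore, there is a unique $m\in W_{z,t}\cap(1+\HH_-)$, namely
\begin{equation}
\label{m}
m=1+\Pi\rho,\qquad(I+\K_g\Pi)\rho=-\K_g1 .
\end{equation}

Let $\Sc$ be the space of functions $\rho$ with $\rho k^n\in L^2(\Gamma)$ for all $n$. Let $\E$ consist of the sums of a polynomial in $k$ and a function $\Pi\rho$, $\rho\in\Sc$. Each $f\in\E$ has a formal expansion $\sum f_nk^{-n}$, in which $f_n=\oint_\Gamma\rho\,k^{n-1}\dk$ for $n\geq1$. Since $(\Pi\rho)k=f_1+\Pi(\rho k)$, the space $\E$ is invariant under multiplication by $k$. On $\E$ we have
\begin{equation}
\label{res}
\{f,f'\}=\sum_n(-1)^nf_{1-n}f_n'^{\,\dagger}.
\end{equation}
In (\ref{m}) the density $\rho=-\K_gm$ is a smooth $\Sc$-valued function of $(z,t)$. We write $m=\xi+j\eta$ and $m_n=\xi_n+j\eta_n$.

\begin{proposition}
\label{psol}
Outside $Z$ the function $U=-\eta_1$ is real, $U$ and $V=-\partial\xi_1$ solve (\ref{mnv}), and $\Psi=me^\theta$ solves (\ref{lin}). Moreover,
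\begin{equation}
\label{dtau}
\partial\log\tau=-\xi_1+{\rm const},\qquad U^2=\partial\db\log\tau,\qquad V=\partial^2\log\tau .
\end{equation}
\end{proposition}

\begin{proof}
Let $D$ be a differential operator in $x,y,t$ with quaternionic coefficients acting from the left. By (\ref{Wzt}), $(D\Psi)e^{-\theta}\in W_{z,t}\cap\E$. If its polynomial part vanishes, then it lies in $N_{z,t}=0$.

The function $(\db\Psi)e^{-\theta}=\db\xi+j(\partial+k)\eta$ has the polynomial part $j\eta_1$. So $\db\Psi+jU\Psi=0$. The identity $\{m,m\}=0$ gives $m_1=m_1^\dagger$, that is, $U$ is real. Thus
$$
\db\xi=U\eta,\qquad(\partial+k)\eta=-U\xi,\qquad\db\xi_1=-U^2,\qquad V_{\bar z}=(U^2)_z .
$$
The complex part of $\{(\partial\Psi)e^{-\theta},m\}=0$ is $2\xi_2-\xi_1^2+\partial\xi_1=0$, whence
\begin{equation}
\label{xi2}
\partial\xi_2+V\xi_1=\frac12V_z .
\end{equation}
The first component of $(\Psi_t-\A\Psi)e^{-\theta}$ has the polynomial part
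$$
-3k(\partial\xi_1+V)-3\Big(\partial\xi_2+V\xi_1-\frac12V_z\Big)=0 .
$$
Using $(\partial+k)\eta=-U\xi$, we find that the second component equals
$$
\eta_t-\eta_{zzz}-\eta_{\bar z\bar z\bar z}+3U(k\xi_z+V\xi)-3U_z\xi_z-3\bar V\eta_{\bar z}-\frac32\bar V_{\bar z}\eta .
$$
Its polynomial part also vanishes, so $\Psi_t=\A\Psi$. Hence the coefficient of $k^{-1}$ in the last expression is zero. By (\ref{xi2}) this is exactly (\ref{mnv}).

It remains to prove the first formula in (\ref{dtau}). The logarithmic derivative of $\tau$ under a variation $\dot g=g\phi$ is
$$
\ell(\phi)={\rm tr}\big((I+\K_g\Pi)^{-1}\K_g{\sf Q}_\phi\big),
$$
where ${\sf Q}_\phi$ has the kernel $(\phi(l)-\phi(k))/(l-k)$. So the derivative of $\log\tau$ along a vector $\zeta\in\C$ is
$$
\ell(k\zeta)-\sum\re(k_\kappa\zeta)\,\ell(1_{\gamma_\kappa}).
$$
For $\phi=k\zeta$ the operator under the trace is $f\mapsto-(\oint_\Gamma f\dk)\zeta\rho$. Its trace is $-2\re(\zeta m_1)=-2\re(\zeta\xi_1)$.

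We claim that $\ell(1_\gamma)$ does not depend on $g$. The range of $\K$ lies in $\HH_-$, so $\tau(g)$ is the determinant of $(PG)(\Pi G)^{-1}$, with both factors restricted to $\HH_-$. For real $s$, the multiplication $E$ by $e^{s1_\gamma}$ preserves $W$ and $\HH_+$. Hence $PEG=(PE)(PG)$ and $\Pi EG=(\Pi E)(\Pi G)$. It follows that $\tau(ge^{s1_\gamma})=\tau(g)\tau(e^{s1_\gamma})$, which proves the claim.
\end{proof}

\subsection{The zeros of the tau function}

We need unique continuation from $k=\infty$, where the contours accumulate.

\begin{lemma}
\label{luc}
Let $f=\Pi\rho$, where $\rho\in\Sc$ is smooth on each contour, and let $f1_{\gamma_\kappa}\in W_{z,t}$ for all the circles $\gamma_\kappa$. If all coefficients $f_n$ vanish, then $f=0$.
\end{lemma}

\begin{proof}
Let $M_\kappa(s)$ be the maximum of $|f|$ on $|k-k_\kappa|=s$, and put $f^\kappa=\K_g(f1_{\gamma_\kappa})$. For large $\kappa$, the functions $g^{\pm1}$ remain uniformly bounded when continued from $\gamma_\kappa$ to the disc $|k-k_\kappa|\leq|\kappa|^{-2}$. By (A1), $|f^\kappa|\leq Cr_\kappa M_\kappa(r_\kappa)$ in the part of this disc outside $\gamma_\kappa$. By (\ref{Wzt}), $f+f^\kappa$ is holomorphic in the whole disc. The maximum principle gives, for large $\kappa$,
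\begin{equation}
\label{max}
M_\kappa(r_\kappa)\leq e^{C_1r_\kappa}M_\kappa(s),\qquad r_\kappa\leq s\leq|\kappa|^{-2}.
\end{equation}

By assumption $fk^n=\Pi(\rho k^n)$, so $|f(k)|\leq C_n|k|^{-n}/{\rm dist}(k,\Gamma)$ for all $n$. Together with (\ref{max}) for $s=|\kappa|^{-2}$, this shows that $f$ decays faster than any power of $|k|$ in the whole of $\overline\Omega$.

Consider the function
$$
\phi(k)=\sum_{|\kappa|>R_1}r_\kappa\log|k-k_\kappa| .
$$
It is harmonic in $\Omega$. As $k\to\infty$ in $\overline\Omega$, it tends to $+\infty$ and is $O(\log|k|)$. Take $R_1$ so large that, for $|\kappa|>R_1$, (\ref{max}) holds with $s=2r_\kappa$ and the sum of all terms other than the $\kappa$-th has gradient at most $1/20$ on $|k-k_\kappa|\leq2r_\kappa$. Then the minimum of $\phi$ on $|k-k_\kappa|=2r_\kappa$ exceeds its maximum on $\gamma_\kappa$ by at least $r_\kappa/2$.

Suppose that $f\neq0$, and let $n>2C_1$. The subharmonic function $|f|e^{n\phi}$ tends to zero at infinity, so it attains its maximum on $\Gamma$. By (\ref{max}), this cannot happen on $\gamma_\kappa$ with $|\kappa|>R_1$. The remaining contours form a compact set $\Gamma'$, and
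$$
|f(k)|\leq C\exp\big(n(\max\nolimits_{\Gamma'}\phi-\phi(k))\big).
$$
Letting $n\to\infty$, we see that $f$ vanishes for large $k$. Since $\Omega$ is connected, this is a contradiction.
\end{proof}

\begin{proposition}
\label{pzeros}
For every $t$ we have $\tau(\cdot,t)\not\equiv0$. Hence Lemma \ref{lsub} applies to $\tau(\cdot,t)$, with $\varrho=U^2$.
\end{proposition}

\begin{proof}
Suppose that $\tau(\cdot,t)\equiv0$. On the open set of $z$ where $\dim\ker(I+\K_g\Pi)$ is minimal, these kernels form a smooth bundle of positive rank. So on some disc there is a smooth nowhere vanishing family $f(z)\in N_{z,t}$, with density $-\K_gf\in\Sc$. By Lemma \ref{luc} there is a least $n\geq1$ such that $f_n\not\equiv0$. The function $(\partial_x^{2n-1}(fe^\theta))e^{-\theta}$ lies in $W_{z,t}\cap\E$ and has the leading term $f_nk^{n-1}$. By (\ref{res}) its pairing with $f$ is $(-1)^nf_nf_n^\dagger\not\equiv0$. This contradicts the isotropy of $W_{z,t}$.
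\end{proof}

\section{The Moutard transformation}
\label{smoutard}

Let $v$ be a smooth $\Q$-valued function on $\gamma_0$, extended by zero to $\Gamma$, and put $\beta=Pv$. Note that $v-\beta\in W$. Outside $Z$ there is a unique $b\in\HH_-$ such that $bg-v\in W$. By (\ref{Wzt}) and $\K\beta=0$, it is
\begin{equation}
\label{b}
b=\Pi(I+\K_g\Pi)^{-1}(\beta g^{-1})\in\E .
\end{equation}
Using the isotropy of $W$ and $\HH_-$, we put
\begin{equation}
\label{F}
\psi=\{mg,\beta\}=\{mg,v\},\qquad F=-\{bg,\beta\}=\{\beta-bg,v\}.
\end{equation}

\begin{proposition}
\label{pmout}
\begin{enumerate}
\item
The map $F$ is an mNV deformation with spinor $\psi$ and potential $U$, $F(0,0)=0$, and
\begin{equation}
\label{db}
d(be^\theta)=-\psi^\dagger dz\,\Psi .
\end{equation}
If $\beta\neq0$, then $F(\cdot,t)$ is nonconstant for every $t$.

\item
For every $c\in\R^3$ the kernel $h'(k,l)=h(k,l)+\beta(-k)^\dagger c\,\beta(l)$ is admissible, and its tau function is
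\begin{equation}
\label{tau1}
\tau'=\tau\,|1-Fc|^2 .
\end{equation}
For $c\neq0$ the corresponding solution $U'$ is obtained from $U$ by the inversion of $S=F-c^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The function $\psi$ is a superposition of the solutions $\Psi(\cdot,k)$, $k\in\gamma_0$, so it solves (\ref{lin}). The coefficients of the form $(d(be^\theta)-b_1dz\,\Psi)e^{-\theta}$ lie in $N_{z,t}=0$. The identity $\{m,b-vg^{-1}\}=0$ gives $b_1=-\psi^\dagger$. This proves (\ref{db}), and pairing it with $v$ gives (\ref{weier}). The identity $\{bg-\beta,bg-\beta\}=0$ gives $F=F^\dagger$, so $F\in\R^3$. At $(0,0)$ we have $b=\beta$ and $F=0$.

If $\psi(\cdot,t)\equiv0$, then $b_1=0$ and $b_{n+1}=-\partial_xb_n$ by (\ref{db}). Lemma \ref{luc} gives $b=0$, so that $v\in W$ and $\beta=0$.

2. Conditions (A1) and (A2) hold because $\beta=O(1/k)$ in $\overline\Omega$. We have $P'f=Pf+\{f,\beta\}c\beta$, so
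\begin{equation}
\label{W1}
W'=\{f:\ f+\{f,\beta\}c\,v\in W\}.
\end{equation}
For $f\in W$ we have $\{f,\beta\}=\{f,v\}$. Thus the elements of $W$ vanishing on $\gamma_0$ belong to $W'$. If $f\in W'$, then $f1_{\gamma_\kappa}$ and $f(1-1_{\gamma_0})$ are such elements. This proves (A3).

Next,
$$
(I+\K_g\Pi)^{-1}(I+\K'_g\Pi)f=f+\{(\Pi f)g,\beta\}\,c\,(I+\K_g\Pi)^{-1}(\beta g^{-1}).
$$
This is a perturbation of the identity of quaternionic rank one. By (\ref{b}) its determinant is $|1+\{bg,\beta\}c|^2$, which is (\ref{tau1}).

Where $\tau\tau'\neq0$, put $\psi'=\psi S^{-1}$ and $m'=m+\psi'b$. Then $m'g-\psi'v\in W$ and $\{m'g,\beta\}=\psi-\psi'F=-\psi'c^{-1}$. By (\ref{W1}), $m'$ is the function (\ref{m}) for $h'$. Hence $m_1'=m_1-\psi S^{-1}\psi^\dagger$, which gives (\ref{inv}). Finally, $\psi'=-\{m'g1_{\gamma_0},\beta\}c$, so $\psi'$ solves (\ref{lin}) for $U',V'$.
\end{proof}

\begin{proposition}
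\label{prem}
Let $\tau(\cdot,t_0)$ have a zero of order $2n_p$ at $p$. Then there are admissible kernels $h=h^{(0)},h^{(1)},\dots,h^{(d)}$, with $d\leq n_p$, such that $\tau^{(d)}(p,t_0)\neq0$ and each $h^{(i-1)}$ is obtained from $h^{(i)}$ as in Proposition \ref{pmout}.
\end{proposition}

\begin{proof}
At $(p,t_0)$ put $N=W\cap G\HH_-$ and $d=\dim_\Q N$. A determinant vanishes at least to the order of the complex dimension of the kernel, so $d\leq n_p$. A nonzero element of $N$ cannot vanish identically on $\gamma_0$, because $\Omega$ is connected. So we can choose $v$ with $\{v,N\}\neq0$. Take a small $c\neq0$ and form $h'$.

Let $f\in N'=W'\cap G\HH_-$. By (\ref{W1}), $f+av\in W$ with $a=\{f,\beta\}c$. Both $f$ and $f+av$ annihilate $N$, so $a=0$. Hence $N'=\{f\in N:\{f,v\}=0\}$, which has dimension $d-1$.

The step can be reversed. Indeed, $P'v=(1+\{v,\beta\}c)\beta$. So $\beta=P'v'$ for a multiple $v'$ of $v$, and $h$ is obtained from $h'$ by means of $v'$ and $-c$. We conclude by induction on $d$.
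\end{proof}

\section{Global solutions of the periodic problem}

\begin{theorem}
\label{th1}
Let $U_0\in C^\infty(T)$ be real, and let $\tau,Z,U,V$ be constructed from the kernel of Lemma \ref{lkernel}. Then the following statements hold.

\begin{enumerate}
\item
The closed set $Z$ is $\Lambda$-periodic and does not meet $t=0$. On $(T\times\R)\setminus Z$ the functions $U,V$ are smooth and satisfy (\ref{mnv}) and (\ref{dtau}), and $U(\cdot,0)=U_0$.

\item
Every time slice $Z_t\subset T$ is finite. The measure $U^2(\cdot,t)\,dx\,dy+\pi\sum_{p\in Z_t}n_p\delta_p$, where $2n_p$ is the order of the zero of $\tau(\cdot,t)$, is weakly continuous in $t$, and
\begin{equation}
\label{mass}
\int_TU^2(\cdot,t)\,dx\,dy+\pi\sum_{p\in Z_t}n_p=\int_TU_0^2\,dx\,dy .
\end{equation}
The maximal classical solution is the restriction of $U$ to the largest interval around $0$ on which $Z_t$ is empty. In particular, it is global if $\int_TU_0^2<\pi$.

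\item
For every $(p,t_0)\in Z$, the solution $U$ is obtained by at most $n_p$ inversions from a solution, not necessarily periodic, which is smooth near $(p,t_0)$. If $n_p=1$, then near this point $U$ is the potential of $-S^{-1}$, where $S$ is a smooth mNV deformation of immersed surfaces with $S(p,t_0)=0$. In this case, for some constants $A$ and $\varphi_0$,
\begin{equation}
\label{limit}
\lim_{r\to0}U(p+re^{i\varphi},t_0)=A\cos2(\varphi-\varphi_0).
\end{equation}

\item
The set $Z$ and the solution $U$ do not depend on the choice of contours. If the initial data converge to $U_0$ in $C^\infty$, then the solutions converge to $U$ in $C^\infty$ on compact sets disjoint from $Z$. For a $C^\infty$-dense set of data, $U$ is real-analytic on the connected set $(T\times\R)\setminus Z$.
\end{enumerate}
\end{theorem}

Statement 4 says that the continuation past the blow-up is canonical: it is the only continuous extension of analytic continuation to all smooth data.

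\begin{proof}
{\it Statements 1 and 2.} For $\lambda\in\Lambda$ put $E_\lambda=e^{k\lambda+q(k)\bar\lambda}$. Since $E_\lambda\Phi_0(w,k)=\Phi_0(w-\lambda,k)$, (\ref{W}) and (\ref{Wzt}) show that right multiplication by $e^{q\bar\lambda}$ maps $W_{z,t}$ onto $W_{z+\lambda,t}$. It preserves $\HH_-$, because $e^{\pm q\bar\lambda}$ is holomorphic near $\overline\Omega$ and equals $1+O(1/k)$. Hence $Z$ is periodic and
$$
m(z+\lambda,t)=m(z,t)e^{q\bar\lambda}.
$$
The coefficient $m_1$ is the limit of $(m-1)k$ as $k\to\infty$ at a fixed distance from $\Gamma$. By (\ref{asym}),
\begin{equation}
\label{m1}
m_1(z+\lambda,t)=m_1(z,t)-[U_0^2]\,\bar\lambda .
\end{equation}
So $U$ and $V$ are periodic, and $[V]=0$ when $Z_t$ is empty. By (\ref{dtau}) and (\ref{m1}), $\tau(\cdot,t)$ satisfies (\ref{quasi}) with $c=[U_0^2]$. Proposition \ref{pzeros} and Lemma \ref{lsub} now give the finiteness of $Z_t$, the weak continuity, and (\ref{mass}).

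By Proposition \ref{padm} and (\ref{asym}), $\Psi_0e^{-kz}\in W_{z,0}\cap(1+\HH_-)$. Hence $\Psi=\Psi_0$ and $U=U_0$ at $t=0$ outside $Z_0$. Then (\ref{mass}) shows that $Z_0$ is empty. By uniqueness, $U$ is the classical solution up to the first singular time in each direction. At that time $U^2dx\,dy$ develops an atom, so the classical solution cannot be extended.

{\it Statement 3.} The first assertion is Proposition \ref{prem}. If $n_p=1$, then by (\ref{tau1}) $\tau$ is a smooth positive multiple of $|S|^2$ near $(p,t_0)$. So $S$ vanishes there and $dS\neq0$. Being conformal, $S$ is an immersion. By the transformation law of the mean curvature,
$$
U=\pm\frac12|\psi|^2\Big(H+\frac{2\,S\cdot{\bf n}}{|S|^2}\Big),
$$
where $\psi$, $H$ and ${\bf n}$ are the spinor, the mean curvature and the normal of $S$. Along a ray, the second term in the bracket tends to minus the normal curvature in the direction of the ray. Euler's formula gives (\ref{limit}).

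{\it Statement 4.} Any two choices of contours have a common enlargement, with a larger $\gamma_0$ and larger radii. By (\ref{W}) and Cauchy's theorem, the restriction of $m$ to the enlarged contours is the function (\ref{m}) for them. So $m_1$ does not depend on the choice. By (\ref{dtau}), neither does $Z$.

For a convergent sequence of data, Lemma \ref{lgap} allows us to use the same $R$, $\gamma_0$ and $r_\kappa$, and all bounds are uniform. We identify the corresponding circles by translations. The kernels of $\K_g$ and ${\sf R}$, their derivatives in $(z,t)$, and the kernel of the off-diagonal part of $\Pi$ converge almost everywhere, with common polynomial bounds. So they converge in the Hilbert--Schmidt norm, locally uniformly in $(z,t)$. The convergence of the solutions follows from (\ref{m}).

Suppose that $a_\kappa=0$ for all large $\kappa$. For these $\kappa$ the construction of $\Psi_0$ and the bound $|h|\leq C/|k-l|$ are valid up to the centre $k_\kappa$. So for $k\in\Gamma$ the function $h(k,\cdot)$ extends holomorphically inside $\gamma_\kappa$, and so do $\rho=-\K_gm$ and $m$. By (A2) and Cauchy's theorem, these circles contribute nothing to $\Pi\rho$, $\K_gm$ or $m_1$. Thus (\ref{m}), together with its homogeneous version, reduces to an equation on finitely many contours. Its coefficients are analytic in $x,y,t$, so $U$ is analytic outside $Z$. The complement of $Z$ is connected, because $Z$ is closed and has finite slices.

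It remains to approximate $U_0$ by such data. We use the numbers $a_\kappa$ as modified Fourier coefficients, as is done for Hill's operator in \cite{P}. Fix $s\geq4$. Consider the real functions $f$ with $\hat f(\nu)=\hat U_0(\nu)$ for $|\nu|\leq n$ and $|\hat f(\nu)|\leq\langle\nu\rangle^{-s}$ for $|\nu|>n$. They form a convex set, compact in the norm $\|\cdot\|_1$, on which $\|f\|_1$ and $|f|_s$ are bounded independently of $n$. For large $n$, Lemma \ref{lgap} shows that the continuous map
$$
\hat f(\kappa)\mapsto\hat f(\kappa)-a_\kappa(f),\qquad|\kappa|>n,
$$
takes this set into itself. By Schauder's theorem it has a fixed point $f$, and $a_\kappa(f)=0$ for $|\kappa|>n$. Lemma \ref{lgap} then gives $|f|_{s+1}<\infty$, and by induction $f$ is smooth. As $n\to\infty$, these functions tend to $U_0$ in $C^{s-3}$, and $s$ is arbitrary.
\end{proof}

\section{Geometry of the global solutions}

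\begin{theorem}
\label{th2}
Let $F_0:T\to\R^3$ be a smooth conformal immersion with potential $U_0$, and let $\tau,Z,U$ be as in Theorem \ref{th1}.

\begin{enumerate}
\item
There is an mNV deformation $F:(T\times\R)\setminus Z\to\R^3$ with potential $U$ and $F(\cdot,0)=F_0$. It is nonconstant for every $t$, and $\tau F$ and $\tau|F|^2$ extend smoothly across $Z$.

\item
If $\W(F_0)<8\pi$, then $F$ extends to a smooth map $T\times\R\to S^3=\R^3\cup\{\infty\}$, and $Z=F^{-1}(\infty)$. Each $F(\cdot,t)$ is a conformal embedding whose M\"obius invariant Willmore functional equals $\W(F_0)$.

\item
If $F_0$ is an embedded torus of revolution which is not real-analytic, then it has M\"obius images in $\R^3$ whose potentials blow up in an arbitrarily short time. In particular, blow-up occurs for tori with $\W$ arbitrarily close to $2\pi^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. We may assume that $F_0(0)=0$. Let $\psi_0$ be the spinor of $F_0$, with $\psi_0(z+\lambda)=\epsilon_\lambda\psi_0(z)$, $\epsilon_\lambda=\pm1$. Put
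$$
B_0(z,k)=-\int_\infty^z\psi_0(w)^\dagger dw\,\Psi_0(w,k),\qquad v=B_0(0,\cdot)1_{\gamma_0},
$$
where we integrate along any ray on which $\re((k+\overline{q(k)})w)\to-\infty$. The function $B_0e^{-kz}$ is holomorphic near $\overline\Omega$ and is $O(1/k)$, so it lies in $\HH_-$. One ray serves for all $k\in\gamma_\kappa$, so $B_01_{\gamma_\kappa}\in W$ by Proposition \ref{padm}. Likewise $B_01_{\gamma_0}-v\in W$, being an integral from $0$ to $z$.

Apply Proposition \ref{pmout} to this $v$, and put $B=be^\theta$. We have just shown that $B=B_0$ at $t=0$. By (\ref{db}), $\psi=\psi_0$ and $F=F_0$ at $t=0$. In particular $\beta\neq0$.

We check that the surfaces remain closed. From $B_0(\lambda,k)=\epsilon_\lambda B_0(0,k)E_\lambda$ we get
$$
w_\lambda:=\epsilon_\lambda vE_\lambda-v\in W .
$$
By the uniqueness of $b$, it follows that $B(z+\lambda,t)=\epsilon_\lambda B(z,t)E_\lambda$. Hence, by (\ref{F}),
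$$
F(z,t)-F(z+\lambda,t)=\{B1_{\gamma_0},w_{-\lambda}\}=\{v,w_{-\lambda}\}.
$$
The right-hand side does not depend on $(z,t)$, and the left-hand side vanishes at $t=0$. So $F$ is periodic. Finally, by (\ref{tau1}) the function $\tau(1-2\re(Fc)+|F|^2|c|^2)$ extends smoothly for every $c\in\R^3$. Therefore so do $\tau F$ and $\tau|F|^2$.

2. Put $\tau_\ba=\tau|F-\ba|^2$ for $\ba\in\R^3$, and $\tau_\infty=\tau$. These functions are smooth, satisfy (\ref{quasi}) with $c=[U_0^2]$, and vanish identically on no time slice. For $\ba\neq0$, $\tau_\ba$ is a multiple of a tau function, so $\partial\db\log\tau_\ba\geq0$ where $\tau_\ba>0$. By continuity the same holds for $\ba=0$. Since $\int_TU_0^2<2\pi$, Lemma \ref{lsub} gives the following form of the Li--Yau inequality \cite{LY}:

\begin{itemize}
\item
{\sl for all $\ba\in S^3$ and $t\in\R$, the function $\tau_\ba(\cdot,t)$ has at most one zero on $T$, and this zero has order two.}
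\end{itemize}

Let $(p,t)\in Z$. Then $\tau F=0$ at this point, since $|\tau F|^2=\tau\cdot\tau|F|^2$. If $\tau|F|^2$ vanished there too, then every $\tau_\ba$ would vanish at $p$. Taking $\ba=F(z_1,t)$ with $z_1\notin Z_t$, we would get two zeros. So $\tau|F|^2\neq0$ on $Z$, and $F/|F|^2=\tau F/(\tau|F|^2)$ is smooth near $Z$ and vanishes on $Z$. Thus $F$ is a smooth map into $S^3$, and $F^{-1}(\ba)$ is the zero set of $\tau_\ba$ for every $\ba\in S^3$.

It follows that $F(\cdot,t)$ is injective. Its differential never vanishes, because the zeros have order two. Being conformal, it is an embedding. Invert it about a point $\ba\neq0$ which does not lie on it. Lemma \ref{lsub}, applied to $\tau_\ba$, shows that the resulting torus has $\W=4\int_TU_0^2$.

3. Here $U_0$ depends only on $x$ in a suitable conformal parameter. Suppose that $F(T,t)\subset F_0(T)$ for all small $t\geq0$. Then the maps $F_0^{-1}\circ F(\cdot,t)$ are conformal and close to the identity, so they are translations. Hence $U_t$ is a multiple of $U_0'$ at $t=0$, and (\ref{mnv}) becomes
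$$
\frac14U_0'''+6U_0^2U_0'={\rm const}\cdot U_0'.
$$
Then $U_0$ is real-analytic. By ellipticity so are $\psi_0$ and $F_0$, contrary to the assumption.

So there are arbitrarily small $t_1>0$ and points $\ba\in F(T,t_1)\setminus F_0(T)$. By Proposition \ref{pmout}, the potentials of the tori $-(F-\ba)^{-1}$ form a classical solution until $\tau_\ba$ acquires a zero. This happens not later than $t_1$, and at that moment the solution concentrates mass by Lemma \ref{lsub}. Finally, $F_0$ can be taken $C^\infty$-close to the Clifford torus, for which $\W=2\pi^2$.
\end{proof}

\section{The Davey--Stewartson II equation}

For complex $U$ the focusing Davey--Stewartson II equation is
\begin{equation}
\label{ds}
U_t=i\big(U_{zz}+U_{\bar z\bar z}+2(V+\bar V)U\big),\qquad V_{\bar z}=(|U|^2)_z .
\end{equation}
Its classical solutions are unique, by the $L^2$ estimate for the difference of two solutions.

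\begin{theorem}
\label{th3}
For every complex $U_0\in C^\infty(T)$, statements 1 and 2 of Theorem \ref{th1} hold for the equation (\ref{ds}), with $U^2$ and $U_0^2$ replaced by $|U|^2$ and $|U_0|^2$.
\end{theorem}

\begin{proof}
We keep the Dirac equation $\db\psi+jU\psi=0$ and mark by $\vee$ the objects belonging to the potential $\bar U_0$. Three steps of the proof have to be changed.

1) In Section \ref{sbloch} we now have $u=\bar U_0e_{-\kappa}$, and the second symmetry (\ref{sym}) reads $L_\kappa(p,q)^\top=-L^\vee_{-\kappa}(-p,-q)$. So $q^\vee(-k)=-q(k)$, and we take $\Gamma^\vee=-\Gamma$. We put $\Phi_0(w,k)=\Psi_0^\vee(w,-k)^\dagger$ and normalize by $[\mu_1(\cdot,k)\mu_1^\vee(\cdot,-k)]=1$. Lemmas \ref{lgap}--\ref{lkernel} hold with the same proofs, with $\bar U_0$ in Lemma \ref{lgap} and with $h(k,l)^\dagger=h^\vee(-l,-k)$ in place of (A2). The form $\{\cdot,\cdot\}$ now pairs $L^2(\Gamma)$ with $L^2(\Gamma^\vee)$, and (\ref{adj}) holds with $P^\vee$ in the second term. The proof of Proposition \ref{padm} gives (\ref{W}) and $W^\perp=W^\vee$.

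2) We take $\theta=kz-ik^2t$. As before, $U=-\eta_1$, $\db\xi=\bar U\eta$, $(\partial+k)\eta=-U\xi$ and $V=-\partial\xi_1$. Put $D=\partial_t+i(\partial^2+2k\partial-\db^2)$. The function $(\Psi_t+\Psi_{xy})e^{-\theta}=D\xi+jD\eta$ has the polynomial part $-2iV-2jiU_z$. So it equals $(-2iV-2jiU_z)m$, and
$$
D\eta=2i\bar V\eta-2iU_z\xi .
$$
Since $\eta_2=U_z-U\xi_1$, the coefficient of $k^{-1}$ in this identity is (\ref{ds}).

3) In Proposition \ref{pzeros} we need a second function to pair with. The operator $PG$ on $\HH_-$ is Fredholm of index zero. So at a zero of $\tau$ the subspace $W_{z,t}+\HH_-$ is closed and proper. Its annihilator is the space $N^\vee$ formed with $g^\vee(k)=1/g(-k)$. At a point where $f_n\neq0$ take a nonzero $f'\in N^\vee$. By Lemma \ref{luc}, applied to $h^\vee$, it has a first nonzero coefficient $f'_{n'}$. The pairing of $(\partial_x^{n+n'-1}(fe^\theta))e^{-\theta}\in W_{z,t}$ with $f'$ is $\pm f_nf_{n'}'^{\,\dagger}\neq0$, a contradiction.

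The proofs of (\ref{dtau}), of Lemma \ref{luc} and of statements 1 and 2 of Theorem \ref{th1} are unchanged.
\end{proof}

\section{Final remarks}

1) For $n_p=1$, formulas (\ref{mass}) and (\ref{limit}) show that the two features of the example in \cite{T15}, the loss of $\pi$ and the limit $-\cos2\varphi$, are general. The constant $A$ vanishes exactly when $S$ passes through the centre of the inversion at an umbilic point.

2) We have not proved that the singular {\it times} are isolated, and we do not expect this for all smooth data. For $\W<8\pi$, Sard's theorem applied to $F:T\times\R\to S^3$ shows that the inverted family $-(F-\ba)^{-1}$ has a discrete singular set for almost every $\ba$.

3) The deformation depends on the choice of the conformal parameter, since a rotation of $z$ changes the equation (\ref{mnv}). Statements 1 and 2 of Theorem \ref{th2} hold for every choice. In statement 3 the parameter is chosen so that the curves $x={\rm const}$ are the parallels.

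4) Two questions remain open. Up to which value of $\W$ do all tori stay immersed in $S^3$? For which tori is the motion almost periodic in time, up to M\"obius transformations?

\end{document}
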